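\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\x}{\times}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Complex structures on stabilized $6$-manifolds]{Simply connected almost complex $6$-manifolds are complex after stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

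\begin{abstract}
We prove that the connected sum of a closed simply connected almost complex $6$-manifold with $k$ copies of $S^3\x S^3$ is a complex manifold for every large $k$. In the spin case the canonical bundle can be taken holomorphically trivial. These spin examples come from the resolution of a finite quotient of a non-K\"ahler family of tori.
\end{abstract}

\maketitle

\section{Introduction}

A closed oriented $6$-manifold has an almost complex structure exactly when $w_2$ lifts to an integral class \cite{Wall}. A problem of Yau \cite[Problem 52]{Yau} asks for a complex structure on every compact almost complex manifold of real dimension at least $6$. Simply connected $6$-manifolds are the first case to consider, because they are classified \cite{Wall,Jupp,Zhubr}. If the homology is torsion-free, the invariants are the cubic form on $H^2$, the classes $w_2$ and $p_1$, and the Betti number $b_3$. The last one counts the summands $S^3\x S^3$ in a connected sum decomposition.

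For $2$-connected manifolds much is known. Calabi and Eckmann \cite{CE} found complex structures on $S^3\x S^3$. By contracting rational curves and smoothing the resulting double points, a method due to Clemens \cite{Clemens}, Friedman \cite{Fr1,Fr2} obtained complex structures with trivial canonical bundle on $\#k(S^3\x S^3)$ for all large $k$. Lu and Tian \cite{LT} extended this to $k\geq2$.

When $H_2\neq0$, the results known to us concern particular families. Okonek and Van de Ven \cite{OV} studied which cubic forms occur on compact complex threefolds, and gave many examples. Simply connected non-K\"ahler threefolds were constructed by Kato \cite{Kato} and, with trivial canonical bundle, by Fine and Panov \cite{FP} and by Hashimoto and Sano \cite{HS}, whose examples have arbitrarily large $b_2$. Taubes \cite{Taubes} showed that the twistor space of any closed oriented $4$-manifold becomes complex after enough blow-ups of the $4$-manifold. None of these construct a complex structure with arbitrarily prescribed cubic form and Pontryagin class. This suggests a stable form of Yau's problem:
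\begin{quote}
\textit{Does every closed simply connected almost complex $6$-manifold become complex after adding enough copies of $S^3\x S^3$?}
\end{quote}
We show that it does. Write $M_k=M\,\#\,k(S^3\x S^3)$.

\begin{theorem}\label{main}
Let $M$ be a closed, oriented, simply connected $6$-manifold which admits an almost complex structure. Then $M_k$ admits a complex structure for all sufficiently large $k$. If $M$ is spin, this structure can be chosen with holomorphically trivial canonical bundle.
\end{theorem}

Torsion in the homology is allowed. Thus, once the invariants other than $b_3$ are fixed, Yau's problem has a positive answer with at most finitely many exceptions. Also, every cubic form of a simply connected almost complex $6$-manifold is that of a compact complex threefold. We say nothing about small $k$, and we do not realize every homotopy class of almost complex structures.

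For the spin case we use the idea of Bazzoni, Fern\'andez and Mu\~noz \cite{BFM} (see also \cite{FM}). One divides a non-K\"ahler manifold with large fundamental group by a finite group, and resolves. The fixed points kill the fundamental group, while a chosen part of $H^2$ survives. We apply this to the pull-back to a curve of the twistor family of a $4$-torus, a type of manifold studied by Calabi \cite{Calabi} and Fei \cite{Fei}. The resolution $Y$ has trivial canonical bundle and fibres over $\PP^1$. The surviving part of $H^2$ is accounted for by a group of sections of arbitrarily large rank. As in Schoen's fibre products \cite{Schoen}, the sections are rigid rational curves. Flopping such curves changes the cubic form and $p_1$ (compare \cite{Fr2}), and we have enough of them to reach any prescribed values. Contracting and smoothing others removes the unwanted homology. For non-spin manifolds we perform the same two operations on a blow-up of $\PP^3$, glued to copies of a threefold of Kato.

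\section{Simply connected $6$-manifolds}\label{sec:top}

Surgery along a $2$-sphere in a $6$-manifold replaces $S^2\x D^4$ with $D^3\x S^3$. In a simply connected manifold, the result of surgery along disjoint $2$-spheres with trivial normal bundles depends only on their homology classes, by general position and because $\pi_2(\mathrm{SO}(4))=0$. It is simply connected, and its $H_2$ is the quotient by these classes. Each surgery lowers the Euler characteristic $\chi$ by $2$, and surgery along a null-homologous sphere adds a summand $S^3\x S^3$. The classes $x\in H^2$ that vanish on the spheres extend over the trace of the surgery, so the numbers $x^3$ and $p_1x$ do not change.

\begin{lemma}\label{lem:torsion}
Let $M$ be as in Theorem \ref{main}. There are a closed simply connected $M'$ with $F=H_2(M')$ free, an integral lift $c\in H^2(M')$ of $w_2$, and classes $z_1,\dots,z_m\in\ker (c\colon F\to\ZZ)$, such that surgery along the $z_i$ gives $M$. We can take $c=0$ if $M$ is spin, and $c$ primitive otherwise.
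\end{lemma}

\begin{proof}
By the Hurewicz theorem and the Whitney trick, generators of the torsion of $H_3(M)$ are represented by disjoint embedded $3$-spheres. Their normal bundles are trivial, as $\pi_2(\mathrm{SO}(3))=0$. Let $M^\circ$ be their complement, $M'$ the result of surgery along them, and $z_i$ their meridians. Then $H_2(M')=H_2(M^\circ)$ is an extension of $H_2(M)$ by $\ZZ^m$, so its torsion injects into $H_2(M)$. Hence $\Ext(H_2(M),\ZZ)\to\Ext(H_2(M^\circ),\ZZ)$ is onto. The first group is the torsion of $H^3(M)$. It is generated by the Poincar\'e duals of the spheres, which vanish on $M^\circ$. So $F$ is free.

The lifts of $w_2(M)$ form a coset of $2H^2(M)$ in the lattice $H^2(M)$. This coset contains $0$ or a primitive vector, and we pull that element back by $F\to H_2(M)$.
\end{proof}

We fix $M',F,c,z_i$ from now on. Let $r$ be the rank of $F$, let $F_0=\ker c$, and regard the elements of $F$ as linear functions on $H=\Hom(F,\ZZ)$. The index polynomial of $M'$ is
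\[
P(x)=\tfrac16\left(x+\tfrac c2\right)^3-\tfrac1{24}\,p_1\left(x+\tfrac c2\right),\qquad x\in H .
\]
It is integer-valued by the spin$^c$ index theorem, it satisfies $P(-c-x)=-P(x)$, and it determines the cubic form and $p_1$. We attach to it the integral quadratic form
\[
q_P(x)=P(x)+P(-x)-2P(0)=\tfrac12\,c\,x^2 .
\]
The classification can be stated as follows.

\begin{theorem}[\cite{Wall,Jupp,Zhubr}]\label{thm:class}
Consider two closed, oriented, simply connected $6$-manifolds with free $H_2$ and equal $b_3$. Every isomorphism of their second homology groups which preserves $w_2$, $p_1$ and the cubic form is induced by an orientation-preserving diffeomorphism.
\end{theorem}

Put $\psi(w)=(w^3-w)/6$.

\begin{lemma}\label{lem:poly}
Let $D$ be an integer-valued polynomial of degree $\leq3$ on $H$ with $D(-c-x)=-D(x)$, $D(0)=0$ and $q_D=0$. Then $D$ is a finite sum of polynomials $\psi(w)$ with $w\in F_0$. The elements $w$ can be taken in a finite set independent of $D$.
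\end{lemma}

\begin{proof}
The polynomial $D$ is odd, so $D(x+c)=D(x)$, and $D$ is a polynomial in a basis $w_i$ of $F_0$. The sums of the $\psi(w)$ form a group, since $\psi(-w)=-\psi(w)$. This group contains $w=\psi(2w)-8\psi(w)$. Taking differences of $\psi$, it also contains $\frac12w_iw_j(w_i+w_j)$, $w_iw_j^2$ and $w_iw_jw_l$.

The third derivatives $D_{ijl}$ are integers. If $x_i$ is the dual basis, then
\[
\tfrac12(D_{iij}+D_{ijj})=D(x_i+x_j)-D(x_i)-D(x_j)\in\ZZ .
\]
So the polynomials just listed, together with the $\psi(w_i)$, can cancel the cubic part of $D$. What remains is an integral linear form.
\end{proof}

\section{Desingularization of double points}\label{sec:nodes}

\begin{definition}
A marking of a compact simply connected complex threefold $Y$ is a homomorphism $f\colon H_2(Y)\to F$ with $c\circ f=c_1(Y)$. We set $P_Y(x)=\int_Ye^{f^*x}\,\mathrm{Td}(Y)$ for $x\in H$.
\end{definition}

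This is given by the same formula as $P$.

A $(-1,-1)$-curve is a smooth rational curve $C\subset Y$ with normal bundle $\cO(-1)^2$. We recall the standard facts from \cite{Clemens,Fr1,Fr2}. The curve can be contracted to an ordinary double point, and the other small resolution $Y^+$ is the flop. It has the same $\pi_1$, $H_2$ and $c_1$. If $x\cdot C=a$, then the flop changes $x^3$ by $-a^3$ and $c_2x$ by $2a$. Hence
\begin{equation}\label{eq:flop}
P_{Y^+}=P_Y-\psi(f[C]).
\end{equation}

Let $\pi\colon Y\to X_0$ contract disjoint $(-1,-1)$-curves $C_1,\dots,C_l$. A smoothing of $X_0$ is diffeomorphic to the surgery of $Y$ along the $C_i$. We have $H^2(Y,T_Y)=H^2(X_0,T_{X_0})$, so this group is invariant under flops, and there is an exact sequence
\begin{equation}\label{eq:ext}
\Ext^1(\Omega^1_{X_0},\cO)\to\CC^l\xrightarrow{\ \delta\ }H^2(Y,T_Y)\to\Ext^2(\Omega^1_{X_0},\cO)\to0 .
\end{equation}
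Here $\CC^l$ parametrizes the first order deformations of the double points. If $K_Y$ is trivial, $\delta$ sends the $i$-th basis vector to a non-zero multiple of $[C_i]\in H^2(Y,\Omega^2)$.

\begin{definition}
We say that $Y$ has property $(\mathrm L)$ if $H^1(Y,\cO)=H^2(Y,\cO)=0$ and $c_1\colon\Pic(Y)\otimes\CC\to H^1(Y,\Omega^1)$ is an isomorphism.
\end{definition}

Blowing up a smooth curve preserves $H^i(\cO)$, and adds the class of the exceptional divisor to both $\Pic$ and $H^1(\Omega^1)$. So $(\mathrm L)$ is invariant under flops.

Case (1) below is in \cite{Fr1}. Case (2) is a version of the theorem of Kawamata, Ran and Tian \cite{Kaw,Ran,Tian}. Since we do not assume the $\partial\bar\partial$-lemma, we include the argument, which follows \cite{Nam}.

\begin{theorem}\label{thm:smooth}
The space $X_0$ can be smoothed in each of the following cases:
\begin{enumerate}
\item $H^2(Y,T_Y)=0$;
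\item $K_Y$ is trivial, $Y$ has property $(\mathrm L)$, and each $[C_i]\in H_2(Y,\QQ)$ lies in the span of the other $[C_j]$.
\end{enumerate}
In case {\rm(2)} the smoothing has trivial canonical bundle.
\end{theorem}

\begin{proof}
In case (1), by \eqref{eq:ext}, the obstruction space vanishes and every local first order deformation is realized globally.

In case (2), Serre duality and $(\mathrm L)$ identify $H^2(Y,\Omega^2)$ with $H_2(Y,\CC)$. So $\ker\delta$ contains a vector with no zero coordinate, and it remains to prove that the deformations of $X_0$ are unobstructed.

The sheaf $\Omega^1_{X_0}$ is reflexive, hence equal to $\pi_*\Omega^1_Y$. So $H^1(\Omega^1_{X_0})$ embeds in the subspace of $H^1(\Omega^1_Y)$ that annihilates all the $C_i$. By $(\mathrm L)$, this subspace is spanned by line bundles of degree zero on the $C_i$, and these descend to $X_0$.

Let $X_n$ be a deformation over $\CC[t]/(t^{n+1})$, and $\Omega_n$ its sheaf of relative differentials, which is flat over the base. Line bundles lift to $X_n$ because $H^2(\cO_{X_0})=0$. Hence $H^1(\Omega_n)\to H^1(\Omega_0)$ is onto, and so $t\colon H^2(\Omega_{n-1})\to H^2(\Omega_n)$ is injective. The dualizing sheaf of a small deformation is trivial because $H^1(\cO_{X_0})=0$. By duality, $\Ext^1(\Omega_n,\cO_{X_n})\to\Ext^1(\Omega_{n-1},\cO_{X_{n-1}})$ is onto. The $T^1$-lifting theorem \cite{Ran,Kaw,FaMa} says that this surjectivity, for all $n$ and $X_n$, implies unobstructedness.
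\end{proof}

\begin{proposition}\label{prop:criterion}
Let $Y$ have a surjective marking $f$ with $P_Y=P$. Let $\cC$ be a finite set of disjoint $(-1,-1)$-curves, consisting of curves whose classes generate $\ker f$ and, for each $i$, two further curves with $f[C]=z_i$. Define $k$ by
\begin{equation}\label{eq:k}
2k=\chi(M)-\chi(Y)+2|\cC| .
\end{equation}
If $k\geq m$, then surgery along $\cC$ gives $M_k$.
\end{proposition}

\begin{proof}
Surgery along the first group of curves gives a manifold with $H_2=F$, $w_2\equiv c$ and index polynomial $P$. By Theorem \ref{thm:class} it is $M'_{k-m}$, compatibly with the identifications of $H_2$. Surgery along one curve of each pair gives $M_{k-m}$. The remaining $m$ curves are then null-homologous.
\end{proof}

\section{A complex $6$-orbifold}\label{sec:orbifold}

Let $\zeta=e^{2\pi i/3}$ and $\Lambda=\ZZ[\zeta]^2\subset W=\CC^2$. The matrices
\[
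\rho_1=\begin{pmatrix}\zeta&1\\0&1\end{pmatrix},\qquad
\rho_2=\begin{pmatrix}1&0\\-\zeta&\zeta\end{pmatrix}
\]
satisfy $\rho_1\rho_2\rho_1=\rho_2\rho_1\rho_2$ and generate a complex reflection group $G\cong \mathrm{SL}(2,\mathbb F_3)$ of order $24$. Its eight elements of order $3$ are reflections, conjugate to $\rho_1^{\pm1}$. Note that
\begin{equation}\label{eq:roots}
\Lambda=(\rho_1-1)\Lambda\oplus(\rho_2-1)\Lambda .
\end{equation}
The group acts on the space of lines $\PP(W)$ through the tetrahedral group. There are three special orbits: the four mirrors, the four root lines, and an orbit of six points. We send them to $0,\infty,1\in\PP(W)/G=\PP^1$.

\begin{lemma}\label{lem:curve}
For every even $n\geq4$ there are a compact connected curve $\Sigma$ with an action of $G$ and an equivariant holomorphic map $\varphi\colon\Sigma\to\PP(W)$ of degree $8n-24$, such that:
\begin{enumerate}
\item $B=\Sigma/G$ is a rational curve;
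\item there are $2n$ non-free orbits, all with stabilizers of order $3$; the map $\varphi$ is unramified on them, and sends $n$ of them to mirrors and $n$ to root lines;
\item the ramification of $\varphi$ is simple and consists of $2n-4$ free orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that for every $n\geq 4$ there are permutations $\sigma_0,\sigma_\infty,\sigma_1$ of $d=4(n-3)$ letters with the following properties. They generate a transitive group. Each of $\sigma_0,\sigma_\infty$ is a product of $n-4$ disjoint $3$-cycles, and they have a common fixed letter $a$. The permutation $\sigma_1$ is a product of $n-3$ disjoint $4$-cycles. Finally, $\sigma_0\sigma_\infty\sigma_1$ is a product of $n-1$ transpositions.

This is clear for $n=4$. To pass to $n+1$, add four new letters $1,2,3,4$ and take $\sigma_0\,(a\,1\,2)$, $(a\,2\,3)\,\sigma_\infty$ and $(1\,3\,4\,2)\,\sigma_1$. This works because $(a\,1\,2)(a\,2\,3)(1\,3\,4\,2)=(3\,4)$. The new common fixed letter is $4$.

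The Riemann existence theorem gives a cover $B\to\PP^1$ of degree $d$ with these monodromies at $0,\infty,1$ and with $n-1$ further simple branch points. The total ramification is $4(n-4)+3(n-3)+n-1=2d-2$, so $B$ is rational.

Let $\tau$ be the $G$-invariant sextic on $W$ which vanishes on the orbit of six points, and let $\Sigma_0=\{y^2=\tau\}\subset\PP(1,1,3)$. Here $-1\in G$ acts as the hyperelliptic involution, so $\Sigma_0\to\PP^1$ is a $G$-cover with branching orders $3,3,4$ at $0,\infty,1$. Let $\Sigma$ be the normalization of $\Sigma_0\x_{\PP^1}B$. Property (2) holds since $\sigma_0$ and $\sigma_\infty$ have $n$ fixed letters each. The ramification of $\varphi$ lies over the $n-3$ preimages of $1$ and the $n-1$ simple ramification points of $B\to\PP^1$. This gives (3).

The stabilizer of a component of $\Sigma$ is generated by elements of order $3$, so it is $G$ or $\ZZ_3$. In the second case $B\to\PP^1$ would factor through $\Sigma_0/\ZZ_3\to\PP^1$, which has degree $8$. This is impossible, as $d\equiv4\bmod 8$.
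\end{proof}

Fix an even $n\geq r+14$ and any pair $(\Sigma,\varphi)$ as in the lemma. Let $\lambda\subset W\otimes\cO_\Sigma$ be the pull-back of the tautological line bundle, and put
\[
E=(W/\lambda)\oplus\lambda^* .
\]
Using a $G$-invariant Hermitian form, each $w\in W$ gives a holomorphic section $(w\bmod\lambda,\ \la\,\cdot\,,w\ra|_\lambda)$ of $E$. This identifies $W$ with each fibre of $E$, as a real vector space. Hence
\[
p\colon N=E/\Lambda\longrightarrow\Sigma
\]
is a holomorphic family of complex tori with an action of $G$. It is equivariantly diffeomorphic to $\Sigma\x W/\Lambda$. Our orbifold is $\widehat N=N/G$.

At a point of $\Sigma$ with non-trivial stabilizer, let $g$ be the generator which acts on the tangent line by $\zeta$. It acts by $\zeta$ on $\Hom(\lambda,W/\lambda)$, since $\varphi$ is unramified there. So it acts on the two summands of $E$ by $(\zeta,1)$ over a mirror and by $(1,\zeta)$ over a root line.

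Let $\cE$ be the vector bundle on $B$ of $G$-invariant local sections of $E$. An invariant section of either summand must vanish on $n$ orbits of $8$ points. Both summands of $\cE$ therefore have degree $(8n-24-8n)/24$, that is,
\begin{equation}\label{eq:E}
\cE\cong\cO(-1)\oplus\cO(-1).
\end{equation}
For $E^*$ the forced zeros are double, and the degrees are $1-n$. Thus
\begin{equation}\label{eq:coh}
H^*(\Sigma,E)^G=0,\qquad \dim H^1(\Sigma,E^*)^G=2n-4 .
\end{equation}
The local system $W$ on $B$ has Euler characteristic $2(2-2n)+2n$, and it has no $H^0$ or $H^2$. So
\begin{equation}\label{eq:HW}
\dim_\CC H^1(\Sigma,W)^G=2n-4 .
\end{equation}

\begin{proposition}\label{prop:hodge}
We have $H^1(N,\cO)^G=0$ and $\dim H^1(N,\Omega^1)^G\leq b_2(\widehat N)=4n-6$.
\end{proposition}

\begin{proof}
The invariant real $2$-forms on $W$ form a line. By the K\"unneth formula and \eqref{eq:HW}, $b_2(\widehat N)=1+2(2n-4)+1$.

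The Hodge bundle of $p$ is $E^*=(W/\lambda)^*\oplus\lambda\subset (W^*\oplus W)\otimes\cO$. Its quotient is $R^1p_*\cO=\lambda^*\oplus W/\lambda\cong E$. The first assertion follows from \eqref{eq:coh} and $H^1(B,\cO)=0$.

Now use $0\to p^*K_\Sigma\to\Omega^1_N\to p^*E^*\to0$. The group $H^1(p^*K_\Sigma)^G$ is built from $H^1(K_\Sigma)^G$ and $H^0(K_\Sigma\otimes E)^G$, which have dimensions $1$ and $2n-4$. The group $H^1(p^*E^*)^G$ is built from $H^1(E^*)^G$, of dimension $2n-4$, and $H^0(E^*\otimes E)^G$. The latter has dimension $2$, because the off-diagonal summands of $E^*\otimes E$ are the non-trivial characters $(\det W)^{\pm1}$.

A class that lifts to $H^1(\Omega^1_N)$ must be annihilated fibrewise by the Kodaira--Spencer class $\theta$. This class is the second fundamental form of the Hodge bundle, so it maps $\lambda$ onto $W/\lambda$ wherever $d\varphi\neq0$. It sends the invariant section $a\otimes a^*$ of $\lambda\otimes\lambda^*$ to $\theta(a)\wedge a^*\neq0$. So $H^0(E^*\otimes E)^G$ contributes at most $1$, and the total is at most $4n-6$.
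\end{proof}

\section{Resolution of the $6$-orbifold}\label{sec:resolution}

Let $A$ be a fibre of $p$ with stabilizer $\la g\ra$. By \eqref{eq:roots}, the sublattice $(g-1)\Lambda$ is primitive, so the fixed locus of $g$ in $A$ is a single elliptic curve. Near it, $g$ acts by
\[
(z,a,b)\mapsto(\zeta z,\zeta a,b),
\]
where $z$ is a coordinate on $\Sigma$ and $(a,b)$ are linear coordinates on $E$. Blow up all these curves and divide by $G$. We obtain a smooth threefold $\widetilde N$, which resolves $\widehat N$.

Each of the $2n$ special fibres of $\widetilde N\to B$ has the form $3D+D'$, where $D'$ is exceptional and $D\cong A/\la g\ra$. The map $D\to A/(g-1)A$ is a $\PP^1$-bundle over an elliptic curve. Each of its fibres is the quotient of an elliptic curve by $\ZZ_3$, and meets $D'$ transversally in the three branch points. Hence $D$ has degree $-1$ on these fibres. By the Fujiki--Nakano criterion \cite{FN}, $D$ is the exceptional divisor of the blow-up of a smooth curve in a complex manifold. We blow down all the divisors $D$, and call the result $Y$. All the fibres of $Y\to B$ are reduced and irreducible. We write $B^\circ$ for the complement of the special points and $Y^\circ$ for its preimage.

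The quotient map $E\to N$ induces a local biholomorphism
\[
\exp\colon\cE\to Y
\]
defined on the total space of $\cE$. Indeed, near a special fibre the coordinates of $\cE$ are $(z^3,a/z,b)$, and these are also coordinates on $\widetilde N$ along $D'-D$. The image of $\exp$ is the complement of the $2n$ curves onto which the divisors $D$ were contracted.

\begin{proposition}\label{prop:Y}
The threefold $Y$ is simply connected and $K_Y$ is trivial. Moreover $H^1(Y,\cO)=H^2(Y,\cO)=0$ and $\dim H^1(Y,\Omega^1)\leq b_2(Y)=4n-6$.
\end{proposition}

\begin{proof}
The group $\pi_1(Y^\circ)=\Lambda\rtimes\pi_1(B^\circ)$ surjects onto $\pi_1(Y)$. The zero section is a sphere, so $\pi_1(B^\circ)$ maps trivially. Therefore $\pi_1(Y)$ is a quotient of the group of coinvariants $\Lambda_G$, which vanishes by \eqref{eq:roots}.

By \eqref{eq:E}, the bundle $K_B\otimes\det\cE^*$ is trivial. A trivialization is a holomorphic volume form on $\cE$ which is invariant under translations, so it descends to $Y^\circ$. The resulting form extends without zeros to the image of $\exp$, and then to $Y$ by Hartogs' theorem.

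We have $H^1(Y,\cO)=H^1(N,\cO)^G=0$, and $H^2(Y,\cO)=0$ by Serre duality. The $2n$ orbits of blow-ups raise the dimensions of the invariant parts of $H^2$ and $H^1(\Omega^1)$ by $2n$. The blow-downs lower both by $2n$. Now apply Proposition \ref{prop:hodge}.
\end{proof}

\section{Topological properties of the sections of $Y$}\label{sec:sections}

Regard $\Lambda$ as a local system on $B^\circ$. Its extension by zero $\Lambda_!$ is a subsheaf of $\cE$. Let
\[
\cM=H^1(B,\Lambda_!)=H^1_c(B^\circ,\Lambda)\cong H_1(B^\circ,\Lambda),
\]
a lattice. Since $H^0(\cE)=H^1(\cE)=0$, each $s\in\cM$ is the coboundary of a unique $h_s\in H^0(B,\cE/\Lambda_!)$. Thus $h_s$ is a multivalued holomorphic section of $\cE$ with periods $s$, and it is additive in $s$. The curve $C_s=\exp(h_s)$ is a section of $Y\to B$ with normal bundle $\cE$. So it is a $(-1,-1)$-curve.

\subsection{Homology classes}
Let $U\subset H_2(Y)$ be the image of the homology $\bigwedge^2_\ZZ\Lambda$ of a smooth fibre. It is a quotient of the group of coinvariants, so its rank is at most $1$.

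We can compute $[C_s]$ with any continuous multivalued section with periods $s$, since two such differ by a global continuous section of $\cE$. Represent $s\in H_1(B^\circ,\Lambda)$ by a graph with edges weighted in $\Lambda$. Take the section of $Y^\circ$ which vanishes outside a thin neighbourhood of the graph and, across each edge, winds around the fibre according to the weight. Suppose that the graphs of $s$ and $s'$ are transverse. At a crossing with weights $v,v'$, the sum of the two sections maps a small square onto the torus $\pm v\wedge v'$. Hence
\begin{equation}\label{eq:quad}
[C_{s+s'}]-[C_s]-[C_{s'}]+[C_0]=s\cdot s'\in U,
\end{equation}
where $s\cdot s'=\sum\pm v\wedge v'$ is the intersection product. In particular $s\mapsto[C_s]$ is a quadratic map.

\begin{proposition}\label{prop:marking}
The threefold $Y$ has property $(\mathrm L)$. There is a homomorphism $f\colon H_2(Y)\to F$ such that $s\mapsto f[C_s]$ is an epimorphism $\cM\to F$ and, if $K$ is its kernel, the classes $[C_s]$ with $s\in K$ generate $\ker f$.
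\end{proposition}

\begin{proof}
The special fibres are reduced and irreducible, so every class of degree zero over $B$ comes from $H_2(Y^\circ)$. The quotient of $H_2(Y^\circ)$ by the homology of the fibre is $H_1(B^\circ,\Lambda)$. The cycle described above, minus the zero section, maps to $\pm s$ in this quotient. So $s\mapsto[C_s]$ induces an epimorphism
\[
\cM\to R=H_2(Y)/(U+\ZZ[C_0]),
\]
and $R$ has rank at least $4n-8$.

Next we find six elements of $\cM$ whose products generate $U$. Among the $2n>24$ standard loops around the special points, there are four, $\gamma_1,\dots,\gamma_4$, with the same monodromy $g$. Let $\gamma$ be the boundary of a thin disc which contains $\gamma_1,\gamma_2,\gamma_3$ and encloses only their three special points. Its monodromy is $g^3=1$. For $v,v'\in\Lambda$ we thus have cycles $(\gamma_1-\gamma_4)\otimes v$ and $\gamma\otimes v'$. They cross twice, where $\gamma_4$ leaves and re-enters the disc, and their product is $\pm(g-1)v\wedge v'$. Two choices of $v$ and four of $v'$ give generators of the image of $(g-1)\Lambda\wedge\Lambda$ in $U$. This image does not change if $g$ is conjugated or inverted. By \eqref{eq:roots} it is all of $U$.

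It follows from \eqref{eq:quad} that the curves $C_s$ generate $H_2(Y)$. Integrating over them shows that $\Pic(Y)\otimes\CC=H^2(Y,\CC)$ injects into $H^1(Y,\Omega^1)$. Together with Proposition \ref{prop:Y}, this gives $(\mathrm L)$.

Since $4n-14\geq r$, there is an epimorphism $R\to F$ which kills our six elements. Let $f$ be the induced map. The group generated by the $[C_s]$ with $s\in K$ contains $[C_0]$ and $U$, and maps onto $\ker(R\to F)$. So it equals $\ker f$.
\end{proof}

\subsection{Disjoint sections}
Choose points $x_1,\dots,x_{2n-4}\in\Sigma$, one in each ramification orbit of $\varphi$. View $h_s$ as a multivalued section of $E$, and differentiate it at $x_j$ in a frame pulled back from $\PP(W)$. As $d\varphi(x_j)=0$, the result does not depend on the branch or on the frame. After choosing a tangent vector and a frame of $\cO(-1)$ at each point, \eqref{eq:E} turns this derivative into a vector
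\[
\xi_j(s)=(\alpha_j(s),\beta_j(s))\in\CC^2 .
\]
We call $s$ \emph{regular} if the vectors $\xi_j(s)$ span $\CC^2$.

\begin{lemma}\label{lem:dense}
Let $S\subset\cM$ be finite, and let $K'$ be any coset in $\cM$ of a finite index subgroup of $K$. The elements $s\in K'$ such that $s-s'$ is regular for all $s'\in S$ are Zariski dense in the real affine span of $K'$.
\end{lemma}

\begin{proof}
The definitions of $h_s$, $\alpha=(\alpha_j)$ and $\beta=(\beta_j)$ extend to $s\in\cM\otimes\RR=H^1_c(B^\circ,W)$. Multiplication by $i$ on $W$ acts on $E$ as $(i,-i)$. So $\alpha$ is complex linear and $\beta$ is antilinear.

Suppose that $\alpha(s)=0$. Use an affine coordinate $x$ on $\PP(W)$ and a frame of $W/\lambda$ in which the sections coming from $W$ are the affine functions of $x$. The derivative with respect to $x$ of the first component of $h_s$ is then holomorphic, even at the ramification points. Assign to each point the element of $W$ which agrees with this component to first order in $x$. This defines a multivalued holomorphic map $\Sigma\to W$ with periods $s$. Its differential lies in $H^0(K_\Sigma\otimes\lambda)^G$, which vanishes by \eqref{eq:coh} and Serre duality. So $s$ maps to zero in $H^1(\Sigma,W)$. The same argument, with $W^*$ in place of $W$, applies if $\beta(s)=0$.

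The map $\cM\otimes\RR\to H^1(\Sigma,W)^G$ is onto, and $K\otimes\RR$ contains a complex subspace of complex codimension at most $r$ in $\cM\otimes\RR$. By \eqref{eq:HW}, it contains a complex plane on which $\alpha$ and $\beta$ are injective. If $\alpha(s)\wedge\beta(s)$ vanished on this plane, polarization would give $\alpha(s)\wedge\beta(s')=0$ for all $s,s'$ in it, which is absurd. So the quadratic map $\alpha\wedge\beta$ is non-zero on $K\otimes\RR$, and hence on each of its translates. Since $s$ is regular exactly when $\alpha(s)\wedge\beta(s)\neq0$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $S\subset\cM$ be a finite set whose non-zero differences are regular. After a small deformation of $(\Sigma,\varphi)$, the curves $C_s$ with $s\in S$ are disjoint.
\end{lemma}

\begin{proof}
Write $\varphi=z^2$ near $x_j$, and move the branch values by replacing this with $z^2+t_j$, equivariantly. We obtain a holomorphic family of pairs as in Lemma \ref{lem:curve} over a polydisc of dimension $2n-4$. Sections \ref{sec:orbifold} and \ref{sec:resolution} apply to the whole family, so $\cM$, $H_2(Y)$ and $f$ do not change. The bundle $\cE$ has no cohomology on each fibre, so $h_s$ is holomorphic on the total space. Regularity is an open condition in $t$.

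By additivity, it suffices to show that for regular $s$ and almost every $t$, the section of $N\to\Sigma$ given by $h=h_s$ has no zeros. The curves are then disjoint in $\widehat N$. They remain so in $Y$, because in $\widetilde N$ they avoid the divisors $D$.

Let $\partial_j$ be the meromorphic lift of $\partial/\partial t_j$ with $\partial_j\varphi=0$. Near $x_j$ it is $\partial/\partial t_j-(2z)^{-1}\partial/\partial z$, and it is holomorphic off the orbit of $x_j$. Compute $\partial_jh$ in frames pulled back from $\PP(W)$. It is single-valued and $G$-invariant. So it is a meromorphic section of $\cE=\cO(-1)\otimes\CC^2$ with at most a simple pole, at the image of $x_j$, where the residue is a fixed non-zero multiple of $\xi_j(s)$. Therefore
\[
\partial_jh=\eta_j\otimes\xi_j(s),
\]
where $\eta_j$ is a meromorphic section of $\cO(-1)$ with one pole and no zeros.

Consider a zero of the section in the total space, at a point with trivial stabilizer. The image of its differential contains every $\xi_j(s)$; at $x_j$ we use $\partial/\partial z$ instead of $\partial_j$. So these zeros form a submanifold of codimension $2$, whose projection to the polydisc has measure zero.

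The points with non-trivial stabilizer form finitely many copies of the polydisc, and the $\partial_j$ are tangent to them. At such a point, evaluation from the fibre of $\cE$ to the fibre of $E$ has rank one. So some $\partial_jh$ is non-zero there, and the section does not vanish identically on any of these copies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for spin manifolds]
Here $c=0$, so the map $f$ of Proposition \ref{prop:marking} is a marking. By Lemma \ref{lem:poly}, $P-P_Y=\sum_a\psi(w_a)$ for some $w_a\in F$. We use Lemma \ref{lem:dense} to choose elements of $\cM$ one after another, with all differences regular.

First choose one element over each $-w_a$ and two over each $z_i$.

Then choose elements of $K$ whose classes $[C_s]$ generate $\ker f$, as follows. The map $s\mapsto[C_s]$ is polynomial, so by Zariski density we can generate a subgroup of some finite index $\nu$. By \eqref{eq:quad}, the class of $[C_s]$ modulo $\nu\ker f$ depends only on $s$ modulo $2\nu K$. Adding one element from each coset of $2\nu K$ in $K$, we generate $\ker f$.

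Finally choose a second such generating set, and then any number of further elements of $K$.

By Lemma \ref{lem:disjoint} we may assume that all the corresponding curves are disjoint. Flop those over the $-w_a$. By \eqref{eq:flop}, the new threefold has index polynomial $P$. It still has trivial canonical bundle and property $(\mathrm L)$. The class of each remaining curve lies in the span of the others, so Theorem \ref{thm:smooth}(2) applies to them. By Proposition \ref{prop:criterion} the smoothing is $M_k$. Each further element of $K$ raises $k$ by one, so all large $k$ occur.
\end{proof}

\section{Non-spin manifolds}\label{sec:nonspin}

Now $c$ is primitive. Replacing $c$ with $-c$ changes the sign of $P(0)$, so we may assume $P(0)\leq0$. Fix $u_0\in F$ with $c(u_0)=1$, and mark $\PP^3$ by sending the class $\ell$ of a line to $4u_0$. We modify $\PP^3$ while keeping $H^2(T)=0$.

\subsection{Blow-ups}
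Let $\pi\colon\widetilde X\to X$ be the blow-up of a smooth connected curve $\Gamma$ of genus $g$ in a marked threefold. Then $R\pi_*T_{\widetilde X}=\ker(T_X\to N_\Gamma)$. So the vanishing of $H^2(T)$ is preserved if $H^1(N_\Gamma)=0$.

We extend the marking by sending the class $e_\Gamma$ of an exceptional fibre to any $u\in F$ with $c(u)=1$, which we call the \emph{label} of $\Gamma$. By the intersection formulas for a blow-up, $P_X$ changes by a polynomial in $u$ and $f[\Gamma]$ without constant term, and its quadratic form changes by
\begin{equation}\label{eq:q}
(g-1)u^2-u\,f[\Gamma].
\end{equation}
Let $\Pi=u_0(u_0+1)(2u_0+1)/6$, so that $q_\Pi=u_0^2$. For a space curve of degree $d$ with label $u_0$, the change of $P_X$ is a polynomial in $u_0$ which is antisymmetric under $u_0\mapsto-1-u_0$. By \eqref{eq:q} it is $(g-1-4d)\Pi$. For a line it is $-5\Pi$.

We also need a curve of large genus with $H^1(N)=0$ (compare \cite{EH}). The maximal minors of a general $12\x13$ matrix of linear forms define a smooth connected curve $\Gamma_*\subset\PP^3$, whose ideal has the resolution
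\[
0\to\cO(-13)^{12}\to\cO(-12)^{13}\to I\to0 .
\]
Here $d=78$ and $g-1=494$, so with label $u_0$ the change is $182\,\Pi$. The normal bundle $N_{\Gamma_*}=\mathcal{E}xt^1(I,I)$ fits in the exact sequence
\[
0\to\cO\to I(12)^{13}\to I(13)^{12}\to N_{\Gamma_*}\to0 .
\]
Since $H^1(I(13))=H^2(I(12))=H^3(\cO)=0$, we get $H^1(N_{\Gamma_*})=0$.

\subsection{Lowering the Todd genus}
Following Kato \cite{Kato}, a \emph{line} in a threefold is a curve with a neighbourhood isomorphic to a neighbourhood of a line in $\PP^3$. The construction in the next lemma is Kato's. The vanishing argument is that of Donaldson and Friedman \cite{DF}.

\begin{lemma}\label{lem:kato}
Let $X$ be a marked threefold with $H^2(T_X)=0$, containing a line of class $\ell$. We can modify $X$ in an arbitrarily small neighbourhood of the line, preserving $\pi_1$, $H_2$, $c_1$ and the vanishing of $H^2(T)$, so that $P_X$ changes by $-\binom{f(\ell)+3}{3}$.
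\end{lemma}

\begin{proof}
The complement of two skew lines in $\PP^3$ is the $\CC^*$-bundle of $\cL=\cO(1,-1)$ over $Q=\PP^1\x\PP^1$. Divide it by $2^\ZZ$. We get a principal bundle with fibre $\CC/\la2\pi i,\log2\ra$, which contains a line lying over the diagonal.

Let $S$ be the blow-up of $Q$ at a point off the diagonal, with exceptional curve $e$. Pull the bundle back to $S$, and add to it the principal bundle induced from $\cO(e)$ by $\CC^*\cong\CC/\la\log2\ra\to\CC/\la2\pi i,\log2\ra$. This does not change the bundle off $e$, so the total space $Z$ still contains a line. The Chern classes $c_1(\cL)$ and $[e]$ are part of a basis of $H^2(S)$. Hence $Z$ is simply connected, and $H_2(Z)\cong\ZZ$ is generated by the line.

The bundle $T_Z$ is an extension of the pull-back of $T_S$ by $\cO$. Both $\cO_S$ and $T_S$ have vanishing $H^1$ and $H^2$, so the Leray spectral sequence gives $H^2(T_Z)=0$. The Chern classes of $Z$ and all of $H^2(Z)$ come from $S$, so its index polynomial is zero.

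Blow up the lines in $X$ and $Z$. The exceptional divisors are copies of $Q$. Their neighbourhoods can be identified with neighbourhoods of the zero sections of $\cL$ and $\cL^{-1}$. The equation $vv'=t$ in $\cL\oplus\cL^{-1}$ defines a smoothing $X_t$ of $\widetilde X\cup_Q\widetilde Z$. For $t\neq0$, it is obtained by removing thin tubes around the two lines and gluing by a projective transformation. The neck has the homotopy type of $S^2\x S^3$, and the statements on $\pi_1$, $H_2$ and $c_1$ follow. The two removed tubes glue to $\PP^3$. By additivity of Chern--Weil integrals, $P_{X_t}=P_X+P_Z-P_{\PP^3}$, as claimed.

Let $\Theta$ be the locally free sheaf of vector fields on the total space of the smoothing that annihilate $t$. On either component of the central fibre it restricts to the kernel of $T\to N_Q$. This has $H^2=0$, because $H^2(T)=0$ and $H^1(Q,\cL^{\pm1})=0$. Also $\Theta|_Q$ is an extension of $T_Q$ by $\cO$, so $H^1(\Theta|_Q)=0$. By the Mayer--Vietoris sequence, $H^2(\Theta)$ vanishes on the central fibre. By semicontinuity, $H^2(T_{X_t})=0$ for small $t\neq 0$.
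\end{proof}

\subsection{A configuration of lines}
Suppose that a line $C\subset\PP^3$ meets the centres of a blow-up transversally, at four distinct points. The normal bundle of its strict transform consists of the local sections of $N_C=\cO(1)^2$ whose value at each of these points lies in the direction of the centre. It has degree $-2$. So we get a $(-1,-1)$-curve exactly when these four conditions on $H^0(N_C)=\CC^4$ are independent.

Two such conditions are always independent. So are the three imposed by pairwise skew lines, since the points and the directions are distinct. In that case $C$ is a ruling of the quadric through the three lines, and the remaining section is tangent to this quadric. A further general condition lowers the dimension by one as long as it is positive.

\begin{proof}[Proof of Theorem \ref{main} for non-spin manifolds]
Identify $F_0$ with $\ZZ^{r-1}$. Let $\Omega\subset F_0$ be a cube centred at $0$ which contains the basis vectors, the $z_i$ and the finite set of Lemma \ref{lem:poly}. We choose the centres of a blow-up of $\PP^3$, together with some other lines which will become $(-1,-1)$-curves.

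\smallskip\noindent\emph{Step 1: the quadratic form.}
For each $w\in\Omega$, take as centres three general lines with label $u_0+w$. We call these the reference lines. We then add further centres in general position, with labels in $u_0+\Omega$, so that the quadratic form agrees with $q_P$ modulo $\ZZ u_0^2$.

This is possible for the following reason. By \eqref{eq:q}, modulo $u_0^2$, a line with label $u_0+w$ contributes $-w^2-6u_0w$, and a translate of $\Gamma_*$ contributes $494w^2+676u_0w$. Using both $w$ and $-w$, we see that the real cone spanned by these contributions is the whole space of quadratic forms modulo $u_0^2$. We may also blow up successively two incident lines with labels $u,u'$. The second one then has normal bundle $\cO\oplus\cO(1)$, and the contribution exceeds that of two skew lines by $uu'$. The products $uu'$ generate all integral quadratic forms. A submonoid of a lattice whose real cone is the whole space is a subgroup. So every contribution can be achieved.

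We shall apply Lemma \ref{lem:kato} exactly $1-P(0)$ times at the end. This adds a polynomial in $u_0$ and corrects the constant term. Let $P_1$ be the index polynomial of the blow-up along the centres chosen so far, with this correction included. By Lemma \ref{lem:poly},
\begin{equation}\label{eq:rest}
P-P_1=\kappa\Pi+\sum_a\psi(w_a),\qquad\kappa\in\ZZ,\quad w_a\in\Omega .
\end{equation}

\smallskip\noindent\emph{Step 2: the transversals.}
Let $m_1,m_2,m_3$ be the reference lines with label $u_0$, and let $Q_0$ be the quadric through them. For each set $J$ of centres in the following list, choose a general line meeting the members of $J$:
\begin{enumerate}
\item[(a)] each set $J\neq\{m_1,m_2,m_3\}$ of at most three reference lines whose labels add up to $|J|u_0$, including the empty set;
\item[(b)] for each other centre of Step 1, with label $u_0+w$, the pair formed by it and one reference line with label $u_0-w$;
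\item[(c)] for each $i$, twice, a single reference line with label $u_0-z_i$;
\item[(d)] for each $a$, a single reference line with label $u_0+w_a$.
\end{enumerate}
Chosen successively, these transversals are disjoint, meet the centres only as prescribed, and do not lie in $Q_0$. This is clear for $|J|\leq1$. For $|J|=2$, take a general plane through a reference line of $J$, and in it a general line through a point of the other member. For $|J|=3$, take a general ruling of the quadric through $J$. Different triples give different quadrics, so every other curve chosen before either meets this quadric in a finite set or is a ruling of the same family.

\smallskip\noindent\emph{Step 3: auxiliary centres.}
For each transversal, add as centres $4-|J|$ general lines meeting it. It then becomes a $(-1,-1)$-curve. Add also some general lines and general translates of $\Gamma_*$. All these auxiliary centres get the label $u_0$. Since $5$ and $182$ are coprime, we can arrange that their total contribution is $\kappa\Pi$.

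Each auxiliary centre $\Gamma$ meets $Q_0$ transversally in at least two points. Take the rulings of $Q_0$ that meet $m_1,m_2,m_3$ and pass through two of these points. Only finitely many such rulings meet the other curves chosen before. So, choosing the auxiliary centres successively, we can arrange that both rulings meet $\Gamma$ once and meet nothing else except $m_1,m_2,m_3$. They become $(-1,-1)$-curves, by transversality. We select one or both of them for each $\Gamma$.

\smallskip\noindent\emph{Step 4: the kernel of the marking.}
The group $H_2$ of the blow-up has as a basis $\ell$ and the classes $e_\Gamma$, and $f$ is onto. The rulings and the curves in (a) and (b) lie in $\ker f$. Consider the quotient of $H_2$ by their classes.

The rulings identify $e_\Gamma$ with $e_0=\ell-e_{m_1}-e_{m_2}-e_{m_3}$ for every auxiliary $\Gamma$. The empty set in (a) gives $\ell=4e_0$. With $\epsilon_\Gamma=e_\Gamma-e_0$, the other relations read $\sum_{\Gamma\in J}\epsilon_\Gamma=0$. Those with $|J|\leq2$ show that $\epsilon_\Gamma=\epsilon(w)$ depends only on the label $u_0+w$, that $\epsilon(0)=0$, and that $\epsilon(-w)=-\epsilon(w)$. Those with $|J|=3$ show that $\epsilon$ is additive on $\Omega$.

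So the quotient is generated by $r$ elements. As it surjects onto $F\cong\ZZ^r$, it is isomorphic to $F$. Hence these curves generate $\ker f$.

\smallskip\noindent\emph{Step 5: conclusion.}
Blow up all the centres. Apply Lemma \ref{lem:kato} along $1-P(0)$ disjoint lines which avoid all the curves above. The curves in (c) and (d) have images $z_i$ and $-w_a$ under $f$. Flop those in (d). By \eqref{eq:flop} and \eqref{eq:rest}, we obtain a marked threefold with index polynomial $P$ and $H^2(T)=0$. Let $\cC$ consist of the selected rulings and the curves in (a), (b) and (c). By Theorem \ref{thm:smooth}(1) and Proposition \ref{prop:criterion}, $M_k$ is complex for the value of $k$ in \eqref{eq:k}, provided that $k\geq m$.

It remains to vary $k$. In Step 3 we can add $5j$ translates of $\Gamma_*$ and $182j$ lines without changing the index polynomial. With one ruling selected for each, $k$ increases by the sum of their genera, which is $2475j$. Selecting second rulings adds any further amount between $0$ and $187j$. The intervals $[2475j,2662j]$ cover all large integers, and the proof is complete.
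\end{proof}

\begin{thebibliography}{99}

\bibitem{BFM} G. Bazzoni, M. Fern\'andez and V. Mu\~noz, \emph{A $6$-dimensional simply connected complex and symplectic manifold with no K\"ahler metric}, J. Symplectic Geom. \textbf{16} (2018).

\bibitem{Calabi} E. Calabi, \emph{Construction and properties of some $6$-dimensional almost complex manifolds}, Trans. Amer. Math. Soc. \textbf{87} (1958).

\bibitem{CE} E. Calabi and B. Eckmann, \emph{A class of compact, complex manifolds which are not algebraic}, Ann. of Math. \textbf{58} (1953).

\bibitem{Clemens} C. H. Clemens, \emph{Double solids}, Adv. Math. \textbf{47} (1983).

\bibitem{DF} S. Donaldson and R. Friedman, \emph{Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity \textbf{2} (1989).

\bibitem{EH} G. Ellingsrud and A. Hirschowitz, \emph{Sur le fibr\'e normal des courbes gauches}, C. R. Acad. Sci. Paris \textbf{299} (1984).

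\bibitem{FaMa} B. Fantechi and M. Manetti, \emph{On the $T^1$-lifting theorem}, J. Algebraic Geom. \textbf{8} (1999).

\bibitem{Fei} T. Fei, \emph{A construction of non-K\"ahler Calabi--Yau manifolds and new solutions to the Strominger system}, Adv. Math. \textbf{302} (2016).

\bibitem{FM} M. Fern\'andez and V. Mu\~noz, \emph{An $8$-dimensional nonformal, simply connected, symplectic manifold}, Ann. of Math. \textbf{167} (2008).

\bibitem{FP} J. Fine and D. Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. \textbf{14} (2010).

\bibitem{Fr1} R. Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. \textbf{274} (1986).

\bibitem{Fr2} R. Friedman, \emph{On threefolds with trivial canonical bundle}, Proc. Sympos. Pure Math. \textbf{53} (1991).

\bibitem{FN} A. Fujiki and S. Nakano, \emph{Supplement to ``On the inverse of monoidal transformation''}, Publ. Res. Inst. Math. Sci. \textbf{7} (1971/72).

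\bibitem{HS} K. Hashimoto and T. Sano, \emph{Examples of non-K\"ahler Calabi--Yau $3$-folds with arbitrarily large $b_2$}, Geom. Topol. \textbf{27} (2023).

\bibitem{Jupp} P. E. Jupp, \emph{Classification of certain $6$-manifolds}, Proc. Cambridge Philos. Soc. \textbf{73} (1973).

\bibitem{Kato} Ma. Kato, \emph{Examples of simply connected compact complex $3$-folds}, Tokyo J. Math. \textbf{5} (1982).

\bibitem{Kaw} Y. Kawamata, \emph{Unobstructed deformations. A remark on a paper of Z. Ran}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem{LT} P. Lu and G. Tian, \emph{The complex structures on connected sums of $S^3\x S^3$}, in: Manifolds and Geometry (Pisa, 1993), Cambridge Univ. Press, 1996.

\bibitem{Nam} Y. Namikawa, \emph{On deformations of Calabi--Yau $3$-folds with terminal singularities}, Topology \textbf{33} (1994).

\bibitem{OV} Ch. Okonek and A. Van de Ven, \emph{Cubic forms and complex $3$-folds}, Enseign. Math. \textbf{41} (1995).

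\bibitem{Ran} Z. Ran, \emph{Deformations of manifolds with torsion or negative canonical bundle}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem{Schoen} C. Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. \textbf{197} (1988).

\bibitem{Taubes} C. H. Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. \textbf{36} (1992).

\bibitem{Tian} G. Tian, \emph{Smoothing $3$-folds with trivial canonical bundle and ordinary double points}, in: Essays on Mirror Manifolds, International Press, 1992.

\bibitem{Wall} C. T. C. Wall, \emph{Classification problems in differential topology. V. On certain $6$-manifolds}, Invent. Math. \textbf{1} (1966).

\bibitem{Yau} S.-T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. \textbf{54}, Part 1 (1993).

\bibitem{Zhubr} A. V. Zhubr, \emph{Closed simply connected six-dimensional manifolds: proofs of classification theorems}, St. Petersburg Math. J. \textbf{12} (2001).

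\end{thebibliography}

\end{document}
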